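\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\cE{\mathcal E}
\def\eps{\varepsilon}
\def\d{\mathrm d}
\def\1{\mathbf 1}
\def\dv{\operatorname{div}}
\def\dist{\operatorname{dist}}

\begin{document}
\title[Weak uniqueness for nondegenerate SDEs]{Weak uniqueness for nondegenerate SDEs: no singular set of positive dimension is removable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study SDEs in $\R^d$, $d\geq3$, with a bounded and uniformly elliptic diffusion matrix. For every closed set $S$ of positive Hausdorff dimension, for instance a line segment, we construct such a matrix which is smooth outside $S$ and for which weak uniqueness fails from every starting point. Together with a theorem of Safonov, this shows that discontinuities on a closed set are always harmless if and only if the set has dimension zero. The matrix can be chosen in $W^{1,p}_{\rm loc}$ for any given $p<d$, so $p=d$ is the exact Sobolev threshold for weak and for pathwise uniqueness.
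\end{abstract}
\maketitle

\section{Introduction and main result}

In this paper we determine the sets on which a nondegenerate diffusion matrix may be discontinuous without any danger for weak uniqueness. We consider the SDE
\begin{equation}\label{SDE}
\d X_t=\sqrt{2a(X_t)}\,\d Z_t;\qquad X_0=x\in\R^d,
\end{equation}
where $Z$ is a standard Brownian motion and $a$ is a Borel function with values in the symmetric $d\times d$ matrices. Our standing assumption is:

\medskip
\noindent{\bf (H)} There is a constant $\Lambda\geq1$ such that $\Lambda^{-1}I\leq a(x)\leq\Lambda I$ for all $x\in\R^d$.
\medskip

Under {\bf (H)} weak solutions exist \cite{Kr80}. The assumption is invariant under the scaling of the noise, and uniqueness theorems at a scale-invariant level of regularity usually need local smallness. For \eqref{SDE}, Stroock and Varadhan \cite{SV} require the local oscillation of $a$ to be small. When the noise is $\alpha$-stable with $\alpha<1$, the $(1-\alpha)$-H\"older seminorm of the drift plays the same role. Zhao \cite{Zh} proved weak uniqueness for a class of such noises when this seminorm is locally small, and asked what happens without smallness; see \cite{CMP} for $\alpha=1$. By localization, a loss of uniqueness can only be created on the closed set where smallness fails. One would like to know how large this set must be. We answer this for \eqref{SDE}, where the question is oldest.

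If $d\leq2$, weak uniqueness always holds \cite[Section 7.3]{SV}. If $d\geq3$, it may fail, by a celebrated example of Nadirashvili \cite{Na}; see also Safonov \cite{Sa99}. These examples come from repeated periodic homogenization, and their sets of discontinuities are not prescribed. On the positive side, uniqueness is known for coefficients which are constant on polyhedra (Bass and Pardoux \cite{BP}), for countable sets of discontinuities with one cluster point (Cerutti, Escauriaza and Fabes \cite{CEF}, extending an argument of Caffarelli), and for closed countable sets (Krylov \cite{Kr92}). Some special coefficients which are discontinuous on a line or a cone are treated in \cite{Kr04}. The strongest result in terms of size is due to Safonov \cite{Sa94}:

\medskip
\noindent{\bf (S)} {\it There is $s_0=s_0(d,\Lambda)>0$ such that weak uniqueness holds whenever $a$ satisfies {\bf (H)} and is continuous outside a closed set of Hausdorff dimension less than $s_0$.}
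\medskip

\noindent(It is formulated there for the Dirichlet problem; see \cite{Kr92} for the equivalence.) To our knowledge, it was not known whether uniqueness can fail when $a$ is continuous outside a line segment, or when $a\in W^{1,2}_{\rm loc}$.

Here is our main result.

\begin{theorem}\label{Main}
Let $d\geq3$, let $S\subset\R^d$ be closed with $\dim_HS>0$, and let $\eps\in(0,1)$. There is a matrix function $a$ satisfying {\bf (H)} such that:
\begin{enumerate}[(i)]
\item $a$ is smooth on $\R^d\setminus S$ and equals $I$ outside a ball;
\item for every integer $k\geq1$ and real $p\geq1$ with $kp\leq d-\eps$, we have $a-I\in W^{k,p}(\R^d)$ and
\begin{equation}\label{Morrey}
\sup_{x\in\R^d,\,t>0}t^{kp-d}\int_{B_t(x)}|\nabla^ka|^p<\infty;
\end{equation}
\item for every $x\in\R^d$, \eqref{SDE} has two weak solutions with different laws.
\end{enumerate}
\end{theorem}

Combining Theorem \ref{Main} with {\bf (S)}, we get a complete characterization.

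\begin{corollary}
Let $d\geq3$ and let $S\subset\R^d$ be closed. Weak uniqueness holds for every $a$ which satisfies {\bf (H)} and is continuous outside $S$ if and only if $\dim_HS=0$.
\end{corollary}

Two special cases are worth stating.

\begin{example}
There is a uniformly elliptic matrix on $\R^3$ which belongs to $W^{1,2}_{\rm loc}\cap W^{2,1}_{\rm loc}$, is smooth outside a line segment, and has an ill-posed martingale problem.
\end{example}

\begin{example}
Let $S$ be a Cantor set of arbitrarily small positive dimension. Theorem \ref{Main} applies, so the exponent $s_0(d,\Lambda)$ in {\bf (S)} must tend to $0$ as $\Lambda\to\infty$.
\end{example}

\begin{remark}
We leave two questions open.
\begin{enumerate}
\item How fast does the best exponent $s_0(d,\Lambda)$ tend to $0$?
\item Which sets are removable when $Z$ in \eqref{SDE} is an $\alpha$-stable process with $\alpha<2$? Our proof uses the locality of the generator.
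\end{enumerate}
\end{remark}

\medskip
We now describe the proof. In \cite{CK,Zh}, weak uniqueness is deduced from a comparison principle for subsolutions and supersolutions. We go in the opposite direction. Put
$$q(x):=x_1^2-x_2^2,\qquad g(x):=|x|^{-d}.$$
We approximate $a$ by two sequences of smooth matrices. For the first, $q+\gamma_0g$ extends from the exterior of the unit ball to a subsolution on $\R^d$; for the second, $-q+\gamma_0g$ does. The sum $2\gamma_0g$ violates the maximum principle, so the two sequences of diffusions have different limits.

The pole of $\pm q+\gamma g$ is harmless while $\gamma$ is small, because $q$ is a saddle. Our main step, Proposition \ref{Block}, replaces one such pole by $K$ poles at prescribed points and replaces $\gamma$ by at most $C\gamma/K$, with $C$ independent of $K$. We connect the $K$ points in series by thin wires. The whole current created by $q$ then passes through each point, while the source of $g$ is shared among them. A set of positive dimension branches often enough to keep $\gamma$ small at all scales.

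Several ingredients have earlier sources. Iterating one block inside regions where a solution is quadratic, and correcting the coefficients to fit a saddle function, are ideas from \cite{Na,Sa99}; see \cite{LST} for a recent multiscale counterexample to $W^{1,1}$ estimates. The use of thin, highly conducting fibres is known for equations in divergence form \cite{CS}. Our fibres carry divergence-free matrix fields, like the Mikado flows of \cite{DS}, so the operator is in divergence and nondivergence form at once. The competition between branching and loss resembles the Ising model on a tree \cite{Ly}.

\medskip
Theorem \ref{Main} also has consequences for strong solutions. Krylov \cite{Kr21} proved strong existence and pathwise uniqueness for \eqref{SDE} under {\bf (H)} when $a\in W^{1,d}_{\rm loc}$. Since pathwise uniqueness implies weak uniqueness, we obtain the following.

\begin{corollary}
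Let $d\geq3$ and $p\geq1$. Weak uniqueness holds for all $a\in W^{1,p}_{\rm loc}$ satisfying {\bf (H)} if and only if $p\geq d$. The same is true for pathwise uniqueness.
\end{corollary}

In \cite{Kr23} the space $W^{1,d}$ is replaced by a smallness condition on a Morrey norm of the type \eqref{Morrey} with $k=1$. Theorem \ref{Main} shows that finiteness of this norm is not enough. It also shows that the uniqueness results for $W^{1,2}$ coefficients which assume bounds on the densities, such as those in \cite{LL,CJ}, cannot be made unconditional.

\medskip
We use the following conventions. $B_r(x)$ is an open ball, $B_r:=B_r(0)$, and $|N|$ is the Lebesgue measure of a set $N$. For symmetric matrices, $A:M:=\operatorname{tr}(AM)$ and $|M|^2:=M:M$. We write $u\equiv v$ when $u-v$ is affine. From now on $d\geq3$.

\section{Some definitions}

Put $L_au:=a:\nabla^2u$. Let $X$ be the canonical process on $C(\R_+;\R^d)$, and let $T_R$ be its exit time from $B_R$.

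\begin{definition}
A probability measure $\P$ on $C(\R_+;\R^d)$ solves the martingale problem $(L_a,\delta_x)$ if $\P(X_0=x)=1$ and $f(X_t)-\int_0^tL_af(X_s)\d s$ is a $\P$-martingale for every $f\in C_c^\infty(\R^d)$.
\end{definition}

These measures are exactly the laws of the weak solutions of \eqref{SDE}. We shall obtain them from the next lemma.

\begin{lemma}\label{Limit}
Let $N_n$ be decreasing open sets with $|N_n|\to0$. Let $a$ and continuous matrix functions $a_n$ satisfy {\bf (H)} with the same $\Lambda$, and suppose $a_n=a$ outside $N_n$. Let $X^n_t=x+\int_0^t\sqrt{2\alpha^n_s}\,\d Z_s$, where $\alpha^n$ is progressively measurable, $\Lambda^{-1}I\leq\alpha^n\leq\Lambda I$, and $\alpha^n_s=a(X^n_s)$ whenever $X^n_s\notin N_n$. Then a subsequence of the laws of $X^n$ converges to a solution of the martingale problem $(L_a,\delta_x)$. Along it the laws of $X_{T_R}$ converge too, for every $R>|x|$.
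\end{lemma}

\begin{proof}
The laws are tight. Let $\P$ be a limit point. Krylov's estimate \cite[Chapter 2]{Kr80} gives
$$\E\int_0^t\1_{N_m}(X^n_s)\d s\leq C(d,\Lambda,t)|N_m|^{1/d}.$$
Since $N_m$ is open, the same bound holds under $\P$. For $n\geq m$ we have $|\alpha^n_s-a_m(X^n_s)|\leq C\1_{N_m}(X^n_s)$, and also $|a-a_m|\leq C\1_{N_m}$. So in the martingale identity we may replace $\alpha^n$ by the continuous function $a_m$, let $n\to\infty$, and replace $a_m$ by $a$, with a total error $O(|N_m|^{1/d})$. Now let $m\to\infty$. By nondegeneracy, $\P$-almost every path has $T_R<\infty$ and leaves $\bar B_R$ immediately after $T_R$. Hence $X_{T_R}$ is a $\P$-a.s. continuous function of the path.
\end{proof}

\begin{definition}
A smooth function $u$ is a solution for $a$ if $L_au=0$, and a subsolution if $L_au\geq0$. A framed ball is a ball $B$ together with a map $\Phi(\xi)=x_B+R_BO_B\xi$ from $B_1$ onto $B$, where $O_B$ is orthogonal. We transport $u$ and $a$ to $B$ by forming $u\circ\Phi^{-1}$ and $O_B(a\circ\Phi^{-1})O_B^T$.
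\end{definition}

Solutions and subsolutions are preserved by transport, by adding affine functions, and by multiplying $a$ by a positive function. Since $\Delta g=2d|x|^{-d-2}$ and $|\nabla^2g|\leq C|x|^{-d-2}$, there is $\eps_0=\eps_0(d)\in(0,1/2)$ such that
\begin{equation}\label{gsub}
L_ag(\cdot-y)\geq0\quad\text{at every point other than $y$ where }|a-I|\leq\eps_0.
\end{equation}
Fix a smooth convex function $\varsigma$ with $\varsigma(t)=|t|$ for $|t|\geq1$, and put $\mathfrak m(s,t):=\frac12(s+t+\varsigma(s-t))$. Thus $\mathfrak m(s,t)=\max\{s,t\}$ if $|s-t|\geq1$.

\begin{lemma}\label{Glue}
\begin{enumerate}[(i)]
\item If $u,v$ are subsolutions for $a$, so is $\mathfrak m(u,v)$.
\item For an annulus $D=\{\rho_1\leq|x|\leq\rho_2\}$ there is $\eps_1=\eps_1(d,D)>0$ with the following property. Suppose that for $j=1,2$ the pair $(a_j,u_j)$ is smooth on $D$ and
$$L_{a_j}u_j=0,\qquad|a_j-I|\leq\eps_1,\qquad\|u_j-q\|_{C^2(D)}\leq\eps_1.$$
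Then there is a smooth pair $(a,u)$ on $D$ with $L_au=0$ and $|a-I|\leq\eps_0$, which equals $(a_j,u_j)$ near $\{|x|=\rho_j\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The function $\mathfrak m$ is convex and nondecreasing in each variable.

(ii) Take a smooth cutoff $\chi$ equal to $1$ near the inner sphere and to $0$ near the outer one. Put $u=\chi u_1+(1-\chi)u_2$, $a^0=\chi a_1+(1-\chi)a_2$ and
$$a=a^0-\frac{a^0:\nabla^2u}{|\nabla^2u|^2}\nabla^2u.$$
We have $\nabla^2u=\nabla^2q+O(\eps_1)$ and $\Delta q=0$. So the correction is smooth and of size $O(\eps_1)$. It vanishes near both spheres.
\end{proof}

\section{Splitting a pole}

This section is devoted to the following statement. The essential point is that $C_0$ does not depend on $K$, on the points or on $r$. The ellipticity constant of $a$ depends on all of them.

\begin{prop}\label{Block}
There are $C_0=C_0(d)\geq1$ and numbers $\delta_K\in(0,1/4)$, $K\geq1$, with the following property. Let $x_1,\dots,x_K\in\bar B_{\delta_K}$ be distinct. For every sufficiently small $r>0$ there are an orthogonal matrix $O$ and a smooth positive definite $a$ such that $a-I$ has compact support in $B_1\setminus\bigcup_i\bar B_{2r}(x_i)$. Moreover, for any points $x_i'\in B_r(x_i)$ there are smooth functions $u,w$ on $\R^d\setminus\{x_1',\dots,x_K'\}$ such that:
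\begin{enumerate}[(a)]
\item $L_au=0$ and $L_aw\geq0$;
\item $u=q$ and $w=g$ outside a compact subset of $B_1$;
\item for $0<|\xi|\leq1$,
$$u(x_i'+rO\xi)\equiv c_iq(\xi),\qquad w(x_i'+rO\xi)\equiv c_i\big(\theta_iq(\xi)+\lambda_ig(\xi)\big),$$
where $c_i>0$, $|\theta_i|\leq C_0$ and $0<\lambda_i\leq C_0/K$.
\end{enumerate}
\end{prop}

We work in $B_4$ instead of $B_1$ and rescale at the end. There are two small parameters $0<\beta\leq\tau_0\leq1/100$. We choose $\tau_0$ first and then $\beta$, both depending only on $d$. In this section $C$ depends only on $d$, and $C'$ may also depend on $\tau_0$. Put
$$\tau:=\beta^2/K^2,\qquad\delta:=\beta^2\tau/K,$$
and let $x_1,\dots,x_K\in\bar B_\delta$ be distinct.

\subsection*{The network}
Consider the lines $\ell_{i,j}=x_i+\R Oe_j$, $1\leq j\leq d$. Since $d\geq3$, a generic orthogonal matrix $O$ makes lines with different $i$ disjoint, and satisfies $Oe_j\neq\pm e_j$. Next choose two \emph{main lines} $m_1,m_2$, parallel to $e_1,e_2$, which meet $B_\delta$ and are disjoint from each other and from all $\ell_{i,j}$. The pairs
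$$(m_1,\ell_{1,1}),\quad(\ell_{1,2},\ell_{2,1}),\quad\dots,\quad(\ell_{K-1,2},\ell_{K,1}),\quad(\ell_{K,2},m_2)$$
consist of skew lines. One after another, we join each pair by a new line which meets both members inside $B_{2\delta}$ and meets no other line chosen so far. To do this, take a point $z\in B_{2\delta}$ of the first member which lies on no other line, and such that the plane through $z$ and the second member contains no other line. Only finitely many $z$ are excluded. This plane meets the other lines in finitely many points, so all but finitely many lines from $z$ to the second member avoid them.

The main lines get weight $\tau_0$. The other $(d+1)K+1$ lines, called \emph{auxiliary}, get weight $\tau$. Let $\Gamma$ be the part of the union of all lines which lies in $\bar B_1$. It is a tree. Its \emph{vertices}, the $3K+2$ crossing points, lie in $B_{2\delta}$, and its \emph{ends} lie on $\partial B_1$. The path from $m_1$ to $m_2$ arrives at each $x_i$ along $\ell_{i,1}$ and leaves along $\ell_{i,2}$.

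We continue each chord outside $B_1$ by two fans of rays. Fix a smooth $f\geq0$ on $[-1,1]$ which vanishes on $[-1,1/2]$ and satisfies $\int_{\mathbb S^{d-1}}f(\omega\cdot e)\,\omega\,\d\omega=e$ for unit vectors $e$. For a chord $\ell$ running from $p_-$ to $p_+$ in the unit direction $e$, define a matrix-valued measure by
$$\int\varphi\,\d\Sigma_\ell=e\otimes e\int_{[p_-,p_+]}\varphi+\sum_\pm\int_{\mathbb S^{d-1}}f(\pm\omega\cdot e)\,\omega\otimes\omega\int_0^\infty\varphi(p_\pm+t\omega)\,\d t\,\d\omega.$$
Then $\dv\Sigma_\ell=0$. Indeed, for a test vector field $\xi$ the chord contributes $e\cdot(\xi(p_+)-\xi(p_-))$ to $\int\nabla\xi:\d\Sigma_\ell$, and the fans contribute the opposite amount.

Let $\Sigma$ be the weighted sum of the $\Sigma_\ell$. The fans do not enter $B_1$, and the total weight is at most $C\tau_0$. Hence $\Sigma$ has mass at most $C\tau_0$ in $B_5$, and on $\{|x|\geq5/4\}$ it has a smooth density of $C^1$ norm at most $C\tau_0$. Put
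$$\cE(\zeta,\zeta'):=\int_{B_5}\nabla\zeta\otimes\nabla\zeta':\d\Sigma,\qquad\langle\zeta,\zeta'\rangle:=\int\nabla\zeta\cdot\nabla\zeta'\,\d x+\cE(\zeta,\zeta').$$
For $R\in\{3,5\}$, let $H_R$ be the completion of $C_c^\infty(B_R)$ in the corresponding norm $\|\cdot\|$.

Any two vertices $z,z'$ are joined in $\Gamma$ by a path of length at most $CK\delta$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{vertices}
|\zeta(z)-\zeta(z')|\leq C(K\delta/\tau)^{1/2}\cE(\zeta,\zeta)^{1/2}=C\beta\,\cE(\zeta,\zeta)^{1/2}.
\end{equation}
Let $p$ be an end of a main line and $0<h\leq1$. Compare $\zeta(p)$ with $\zeta(p+t\omega)$ along a ray, and average over the fan and over $t\in[h,2h]$. With Poincar\'e's inequality this gives, for $\zeta\in C_c^\infty(B_5)$,
\begin{equation}\label{ends}
|\zeta(p)|\leq C_h\|\zeta\|_{L^2}+C\sqrt{h/\tau_0}\,\cE(\zeta,\zeta)^{1/2}\leq\big(C_h+C\sqrt{h/\tau_0}\big)\|\zeta\|,
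\end{equation}
where $C_h$ depends only on $d$ and $h$. Following the main line to its vertex and using \eqref{vertices}, we get $|\zeta(x_i)|\leq C'\|\zeta\|$.

Thus every element of $H_R$ defines, by continuity, a function in $H_0^1(B_R)$ and a continuous function on $\Gamma$ which is $H^1$ on each edge. Values on $\Gamma$ always refer to the latter. Define $\phi\in H_5$ and $W\in H_3$ by
\begin{equation}\label{netproblem}
\langle\phi,\zeta\rangle=-\cE(q,\zeta)\quad(\zeta\in H_5),\qquad\langle W,\zeta\rangle=\sum_{i=1}^K\zeta(x_i)\quad(\zeta\in H_3),
\end{equation}
and put $U:=q+\phi$. Then
\begin{equation}\label{energy}
\|\phi\|+\cE(U,U)^{1/2}\leq C\sqrt{\tau_0},\qquad\|W\|\leq C'K.
\end{equation}

Suppose that $V$ is affine on each edge of $\Gamma$. Its \emph{flux} along an oriented edge is the weight of the edge times the slope of $V$. For a fixed $i$, let $J_j^\pm(V)$ be the flux along the edge leaving $x_i$ in the direction $\pm Oe_j$, and put $\kappa_j(V):=J_j^+(V)+J_j^-(V)$.

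\begin{lemma}\label{Network}
The functions $U$ and $W$ are affine on each edge. If $\tau_0$ and then $\beta$ are small enough, then at every $x_i$
\begin{align*}
\textstyle\sum_j\kappa_j(U)&=0,&\kappa_1(U)&\geq\tau_0,&|\kappa_j(U)|&\leq C\beta/K\quad(j\geq3),\\
\textstyle\sum_j\kappa_j(W)&=-1,&|\kappa_1(W)|&\leq C'K,&|\kappa_j(W)|&\leq C'\beta\quad(j\geq3).
\end{align*}
\end{lemma}

\begin{proof}
Take smooth cutoffs $\chi_n$ equal to $1$ near $\Gamma$, supported within distance $1/n$ of $\Gamma$, with $|\nabla\chi_n|\leq Cn$. Let $\zeta\in C_c^\infty(B_1)$. Since $d\geq3$, the sequence $\nabla(\chi_n\zeta)$ is bounded in $L^2$, and the measure of its support tends to $0$. So it tends to $0$ weakly. Testing \eqref{netproblem} with $\chi_n\zeta$, we obtain
$$\cE(U,\zeta)=0,\qquad\cE(W,\zeta)=\sum_i\zeta(x_i).$$
Hence $U$ and $W$ are affine on the edges and satisfy Kirchhoff's law: the sum of the outgoing fluxes at a vertex is $0$, except for $W$ at the points $x_i$, where it is $-1$. This proves the two identities.

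An edge leading to an end has length at least $1/2$. By \eqref{energy}, the flux at an end of an auxiliary line is therefore at most $C\sqrt\tau=C\beta/K$ in absolute value for $U$, and at most $C'K\sqrt\tau=C'\beta$ for $W$. For $j\geq3$ the only vertex on $\ell_{i,j}$ is $x_i$, so the bounds for $j\geq3$ follow. Similarly, the flux of $W$ at an end of a main line is at most $C'K$ in absolute value.

Let $I_1(V)$ and $I_2(V)$ be the total outward fluxes at the two ends of $m_1$ and of $m_2$. Sum Kirchhoff's law over the part of $\Gamma\setminus\{x_i\}$ attached to $\ell_{i,1}$. This part contains $m_1\cap\Gamma$, misses $m_2$, and has at most $CK$ auxiliary ends. We get $|\kappa_1(W)|\leq C'K$ and $|\kappa_1(U)-I_1(U)|\leq C\beta$. Summing over the whole tree gives $|I_1(U)+I_2(U)|\leq C\beta$.

By \eqref{ends} and \eqref{energy}, $|\phi(p)|\leq C_h\sqrt{\tau_0}+C\sqrt h$ at the ends of the main lines. Choose $h$ and then $\tau_0$ small. Then $U\geq0.9$ at both ends of $m_1$ and $U\leq-0.9$ at both ends of $m_2$. Let $z_1,z_2$ be the vertices on $m_1,m_2$. For small $\beta$, \eqref{vertices} gives $|U(z_1)-U(z_2)|\leq0.1$. So $U(z_1)\leq0.1$ or $U(z_2)\geq0$, and
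$$\max\{I_1(U),-I_2(U)\}\geq2\tau_0\cdot\frac{0.8}{1+2\delta}\geq\frac32\tau_0.$$
Therefore $\kappa_1(U)\geq\frac32\tau_0-C\beta\geq\tau_0$ if $\beta$ is small.
\end{proof}

\subsection*{Thickening the network}
Let $Q:=[-1/2,1/2]^d$ and
$$A_r(x):=I+r^{-d}\,\Sigma(x+rOQ).$$
This matrix field is bounded, $A_r\geq I$ and $\dv A_r=0$. For small $r$ it equals $(1+\tau r^{1-d})I$ on each cube $x_i+rOQ$. Fix a smooth radial probability density $\vartheta$ supported in $B_{1/10}$. Let $U_r\in q+H_0^1(B_{5-dr})$ and $W_r\in H_0^1(B_{3-dr})$ be the weak solutions, in these balls, of
\begin{equation}\label{thick}
\dv(A_r\nabla U_r)=0,\qquad-\dv(A_r\nabla W_r)=\sum_ir^{-d}\vartheta\Big(\frac{x-x_i}r\Big).
\end{equation}
Let $G$ be the mean-zero solution of $-\Delta G=\vartheta-1$ in $Q$ with zero Neumann data. For a fixed $i$ and $y\in Q$, write
$$\widehat v(y):=\frac\tau r\,v(x_i+rOy),\qquad P_V(y):=\frac12\sum_j\Big(\kappa_j(V)y_j^2+\big(J_j^+(V)-J_j^-(V)\big)y_j\Big).$$

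\begin{lemma}\label{Blowup}
We have $\|U_r-q\|_{L^2}\leq C\sqrt{\tau_0}$. As $r\to0$ with the network fixed, $\widehat U_r\to P_U$ and $\widehat W_r\to P_W+G$ in $L^1(Q)$ modulo constants.
\end{lemma}

\begin{proof}
{\it Step 1: convergence in energy.} For $\zeta\in C_c^\infty(B_{R-dr})$ define $T\zeta\in L^2(Q;H_R)$ by $(T\zeta)(y)=\zeta(\cdot+rOy)$. By Fubini's theorem,
$$\int_Q\|(T\zeta)(y)\|^2\d y=\int A_r\nabla\zeta\cdot\nabla\zeta\,\d x.$$
So $T$ extends to an isometry on $H_0^1(B_{R-dr})$ with this energy norm. We regard $\phi$ and $W$ as constant functions of $y$.

Since $\dv\Sigma=0$, we have $-\cE(q,\zeta)=\int\zeta\,\nabla^2q:\d\Sigma$. The matrix $\nabla^2q$ is constant and traceless. Hence
$$\int_Q\langle\phi,(T\zeta)(y)\rangle\d y=\int\zeta\,A_r:\nabla^2q=-\int A_r\nabla q\cdot\nabla\zeta=\int A_r\nabla(U_r-q)\cdot\nabla\zeta.$$
Thus $T(U_r-q)$ is the orthogonal projection of $\phi$ onto the range of $T$. With \eqref{energy} and Poincar\'e's inequality, this proves the first assertion. For each fixed $\zeta\in C_c^\infty(B_R)$ we have $T\zeta\to\zeta$ as $r\to0$. These functions are dense in $H_R$, so $T(U_r-q)\to\phi$ in $L^2(Q;H_5)$.

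In the same way, the projection of $W$ converges to $W$. It equals $TW_r'$, where $W_r'$ solves the second problem in \eqref{thick} with the right-hand side $\sum_ir^{-d}\1_{x_i+rOQ}$. Poincar\'e's inequality on the cubes gives
$$\Big|\int_Q(\vartheta(y)-1)\zeta(x_i+rOy)\d y\Big|\leq C\Big(\frac r\tau\int A_r\nabla\zeta\cdot\nabla\zeta\Big)^{1/2}.$$
So the energy of $W_r-W_r'$ tends to $0$, and $TW_r\to W$ in $L^2(Q;H_3)$.

\smallskip
{\it Step 2: the Neumann problem in a cube.} Let $(V_r,V,\iota)$ stand for $(U_r,U,0)$ or $(W_r,W,1)$. Use coordinates with origin $x_i$ and axes $\ell_{i,j}$. Fix $l>0$ such that $B_{3l}\cap\Gamma$ consists only of the axes. For small $r$, in $B_{2l}$ we have
$$A_r=I+\tau r^{1-d}\sum_j\1_{D_j}\,e_j\otimes e_j,\qquad D_j:=rQ+\R e_j.$$
For the face $F$ of $Q$ with outer normal $\nu=\pm e_j$, put $J_F:=J_j^\pm(V)$. Step 1 and Fubini's theorem imply
\begin{equation}\label{conv}
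\nabla V_r\to\nabla V\ \text{ in }L^2(B_{2l}),\qquad\int_F\int_0^l\big|\tau\,\partial_\nu V_r(ry+t\nu)-J_F\big|^2\d t\,\d y\to0.
\end{equation}

Let $\zeta\in C^1(Q)$ and let $\pi$ be the nearest point projection onto $Q$. We test \eqref{thick} with
$$\psi(x)=\zeta\big(\pi(x/r)\big)\Big(1-\frac{\dist(x,rQ)}l\Big)_+\Big(1-\frac{\dist(x,\bigcup_jD_j)}r\Big)_+.$$
Its gradient is at most $C\|\zeta\|_{C^1}/r$ and its support has measure $O(r^{d-1})$. Since $d\geq3$, the first part of \eqref{conv} gives $\int\nabla V_r\cdot\nabla\psi=o(1)\|\zeta\|_{C^1}$, uniformly in $\zeta$. Also $\psi(ry+t\nu)=\zeta(y)(1-t/l)_+$ for $y\in F$ and $t\geq0$. Hence
$$\int_Q\nabla\widehat V_r\cdot\nabla\zeta-\sum_F\int_F\frac{\zeta(y)}l\int_0^l\tau\,\partial_\nu V_r(ry+t\nu)\,\d t\,\d y=\iota\int_Q\vartheta\zeta+o(1)\|\zeta\|_{C^1}.$$
By \eqref{conv}, the sum over the faces may be replaced by $\sum_FJ_F\int_F\zeta$. Now $\partial_\nu P_V=J_F$ on $F$, and $\Delta P_V=-\iota$ by Lemma \ref{Network}. Therefore
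\begin{equation}\label{dual}
\int_Q\nabla(\widehat V_r-P_V-\iota G)\cdot\nabla\zeta=o(1)\|\zeta\|_{C^1}.
\end{equation}
For a bounded mean-zero function $\varphi$ on $Q$, let $\zeta$ be the mean-zero solution of $-\Delta\zeta=\varphi$ with zero Neumann data. Even reflection turns this into a periodic problem, so $\|\zeta\|_{C^1}\leq C\|\varphi\|_\infty$. Inserting $\zeta$ in \eqref{dual} proves the lemma by duality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Block}]
For each $i$, put $\kappa:=\kappa_1(U)\geq\tau_0$ and $\theta:=\kappa_1(W)/\kappa$, so that $|\theta|\leq C'K$. By Lemma \ref{Network}, the quadratic part of $P_U$ is $\frac\kappa2q$ up to coefficients of size $C\beta$. In $P_W-\theta P_U$ the coefficient of $y_1^2$ vanishes and those of $y_3^2,\dots,y_d^2$ are at most $C'\beta$. The $d$ coefficients add up to $-1/2$, so all of them are bounded by $C'$. By Lemma \ref{Blowup}, for every sufficiently small $r$ and every $i$,
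\begin{equation}\label{local}
\widehat U_r\equiv\tfrac\kappa2(q+E_0),\quad\widehat W_r\equiv\theta\widehat U_r+E_1,\qquad\|E_0\|_{L^1(Q)}\leq C'\beta,\quad\|E_1\|_{L^1(Q)}\leq C'.
\end{equation}

Fix such an $r$. Let $A$ be a mollification of $A_r$ at a much smaller scale. As this scale tends to $0$, the coefficients converge boundedly and almost everywhere, so the solutions of \eqref{thick} converge in $H^1$. We may thus replace $A_r$ by $A$ in \eqref{thick}, and keep the notation $U_r,W_r$, the bounds \eqref{local}, and $\|U_r-q\|_{L^2}\leq C\sqrt{\tau_0}$. Now the solutions are smooth, and $\dv(A\nabla\,\cdot)=L_A$ because $\dv A=0$. Moreover $A=(1+\tau r^{1-d})I$ on $B_{0.45r}(x_i)$, and $A-I$ has $C^1$ norm at most $C\tau_0$ on $\{|x|\geq3/2\}$. We modify $(A,U_r,W_r)$ near the points $x_i$ and then in the outer region.

\smallskip
{\it Near $x_i$.} Multiply $A$ by a smooth positive function, equal to $1$ outside $B_{0.45r}(x_i)$, so that $A=I$ on $B_{0.4r}(x_i)$. We use the variable $y$. In $B_{0.45}$ we have $\Delta E_0=0$ and $-\Delta E_1=c\vartheta$ with a constant $c\in(0,1)$. By \eqref{local} and interior estimates,
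$$\|E_0\|_{C^2(B_{0.4})}\leq C'\beta,\qquad\|E_1\|_{L^\infty(B_{0.4})}\leq C'.$$
For small $\beta$, Lemma \ref{Glue}(ii) on $\{0.05\leq|y|\leq0.1\}$ gives a pair $(\tilde a,\tilde u)$ on $B_{0.4}$ with $L_{\tilde a}\tilde u=0$ and $|\tilde a-I|\leq\eps_0$. It equals $(I,q)$ on $B_{0.05}$ and $(I,q+E_0)$ outside $B_{0.1}$.

Let $x_i'=x_i+rOy'$ with $|y'|<0.01$, and put
$$\tilde E:=\mathfrak m\big(E_1,\;M(g(\cdot-y')-4^d)\big).$$
We have $|y-y'|\leq0.21$ on $B_{0.2}$ and $|y-y'|\geq0.29$ outside $B_{0.3}$. So we can choose $M=C'$ such that $\tilde E=M(g(\cdot-y')-4^d)$ on $B_{0.2}$ and $\tilde E=E_1$ on $B_{0.4}\setminus B_{0.3}$. Then $\tilde E$ is a subsolution for $\tilde a$ away from $y'$. This follows from \eqref{gsub} in $B_{0.2}$, and from Lemma \ref{Glue}(i) outside $\bar B_{0.1}$, where $E_1$ is harmonic.

In $B_{0.4}$ we replace the coefficients by $\tilde a$, and $\widehat U_r,\widehat W_r$ by
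$$\widehat u=\widehat U_r+\tfrac\kappa2(\tilde u-q-E_0),\qquad\widehat w_0=\widehat W_r+\theta(\widehat u-\widehat U_r)+\tilde E-E_1.$$
Nothing changes outside $B_{0.3}$, and $\widehat u\equiv\frac\kappa2\tilde u$, $\widehat w_0\equiv\theta\widehat u+\tilde E$. Doing this for all $i$, we obtain a solution $u$ and a subsolution $w_0$ with
\begin{equation}\label{inner}
\widehat u\equiv\tfrac\kappa2q(\cdot-y'),\qquad\widehat w_0\equiv\theta\widehat u+Mg(\cdot-y')\qquad\text{on }B_{0.05}\setminus\{y'\}.
\end{equation}
The new coefficients do not depend on the points $x_i'$.

\smallskip
{\it The outer region.} The interior Schauder estimate for $L_A(U_r-q)=-(A-I):\nabla^2q$ shows that $U_r-q$ has $C^2$ norm at most $C\sqrt{\tau_0}$ on $\{3\leq|x|\leq4\}$. For small $\tau_0$, Lemma \ref{Glue}(ii) joins $(A,U_r)$ to $(I,q)$ across this annulus. This defines $a$ and $u$ on $\R^d$, with $|a-I|\leq\eps_0$ outside $B_{3/2}$.

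By the maximum principle, $W_r\geq0$. It is a solution on $\{3/2<|x|<5/2\}$, and the flux of $-A\nabla W_r$ through $\partial B_2$ is $K$. The gradient estimate and Harnack's inequality in this annulus give
$$K\leq C\max_{\partial B_2}|\nabla W_r|\leq C_*\min_{\partial B_2}W_r,\qquad C_*=C_*(d).$$
Put $w_1:=3C_*K^{-1}w_0-1$. Then $w_1\geq2>g+1$ on $\partial B_2$, and $w_1=-1<g-1$ on $\partial B_{3-dr}$. Define $w:=w_1$ in $B_2$, $w:=\mathfrak m(w_1,g)$ in $B_{3-dr}\setminus B_2$, and $w:=g$ elsewhere. By \eqref{gsub} and Lemma \ref{Glue}(i), $w$ is a smooth subsolution away from the points $x_i'$.

By \eqref{inner}, on $B_{0.05}\setminus\{y'\}$ we have $\widehat w\equiv\frac\kappa2(\theta'q+\lambda'g)(\cdot-y')$, where
$$|\theta'|=\frac{3C_*|\theta|}K\leq C',\qquad0<\lambda'=\frac{6C_*M}{\kappa K}\leq\frac{C'}K.$$
Finally, pass to $a(4x)$, $u(4x)/16$ and $4^dw(4x)$, and write $y-y'=\xi/100$. This changes $\theta'$ and $\lambda'$ by factors depending only on $d$. We obtain the proposition with $\delta_K=\delta/4$ and with $r/400$ in place of $r$.
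\end{proof}

\section{Ill-posedness of martingale problem}

We first find a tree inside $S$. A single step in it may cross arbitrarily many scales, but along every branch the average number of scales per step is bounded. Below, $v$ runs over the finite words in the letters $1,\dots,K$, and $|v|$ is the length of $v$.

\begin{lemma}\label{Tree}
Let $S$ be closed with $\dim_HS>0$, and let $K\geq2$. There is $\varrho\in(0,1)$ such that for every $\eta\in(0,\varrho/8]$ one can find balls $\bar B_{t_v}(x_v)$ meeting $S$ and a constant $\eta'>0$ with
$$|x_{vi}-x_v|\leq2t_v,\qquad|x_{vi}-x_{vj}|\geq\tfrac12\varrho t_v\ \ (i\neq j),\qquad t_{vi}\leq\eta t_v,\qquad t_v\geq(\eta')^{|v|}t_\emptyset.$$
\end{lemma}

\begin{proof}
By Frostman's lemma \cite[Theorem 8.8]{Ma}, there are $s\in(0,1]$ and a nonzero finite measure $\mu$ on $S$ with $\mu(\bar B_t(x))\leq t^s$ for all $x$ and $t$. Call $\mu(\bar B_t(x))/t^s$ the density of the ball; it is at most $1$. Put $\varrho:=(4K)^{-1/s}\leq1/8$. We say that a ball $D=\bar B_t(x)$ with $\mu(D)>0$ is \emph{spread} if
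$$\mu(\bar B_{\varrho t}(y))\leq\mu(D)/(2K)\quad\text{for all }y\in D.$$
If $D$ is not spread, some ball $\bar B_{\varrho t}(y)$ with $y\in D$ has at least twice its density. Repeating this, we arrive after a finite number $j\geq0$ of steps at a spread ball $D^*$. Its radius is $\varrho^jt$, its centre is within $2t$ of $x$, and its density is at least $2^j$ times that of $D$.

Start with any spread ball $\bar B_{t_\emptyset}(x_\emptyset)$, and suppose that the spread ball $D=\bar B_{t_v}(x_v)$ has been chosen. It is covered by $C\eta^{-d}$ sets of diameter at most $\eta t_v$. So for a small $c=c(d)>0$, the points $y\in D$ with
$$\mu(\bar B_{\eta t_v}(y))\geq c\eta^d\mu(D)$$
have measure at least $\mu(D)/2$. Since $D$ is spread, we can successively choose $K$ such points $y_1,\dots,y_K$ at mutual distances greater than $\varrho t_v$. Let $\bar B_{t_{vi}}(x_{vi}):=(\bar B_{\eta t_v}(y_i))^*$, and let $j_{vi}$ be the number of steps used. The first three inequalities follow from $|x_{vi}-y_i|\leq2\eta t_v$ and $t_{vi}=\eta\varrho^{j_{vi}}t_v$.

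From $v$ to $vi$ the density is multiplied by at least $c\eta^d2^{j_{vi}}$, and it never exceeds $1$. Hence the sum of the numbers $j$ along the branch leading to $v$ is at most a constant times $|v|$. This gives the last inequality.
\end{proof}

We can now prove the main result.

\begin{proof}[Proof of Theorem \ref{Main}]
We call a matrix function given by Proposition \ref{Block} a \emph{block}. Its \emph{children} are the balls $B_r(x_i')$, framed by $\xi\mapsto x_i'+rO\xi$. We always take $r$ so small that the balls $\bar B_{2r}(x_i)$ are disjoint and lie in $B_{1/2}$. To insert a block in a framed ball means to transport it there together with its children.

\smallskip
{\it Step 1: a finite family of blocks.} Fix an integer $K\geq(2C_0)^3$, put $\delta=\delta_K$, and take $\varrho$ from Lemma \ref{Tree}. Proposition \ref{Block} for the single point $x_1=x_1'=0$ gives $r_0\in(0,1/4)$ and, for each $j\geq1$, a block whose only child is $B_{r_0^j}$. We call it the \emph{zoom block} of length $j$.

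Consider the compact set of $K$-tuples in $\bar B_\delta$ with mutual distances at least $\varrho\delta r_0/4$. For each tuple, Proposition \ref{Block} gives a block which serves a whole neighbourhood of that tuple. So finitely many blocks serve all of them. We call these the \emph{branching blocks}. Let $r_*$ be the smallest radius of their children. Fix
$$0<\eta\leq\min\{\varrho/8,\;r_*,\;(2K)^{-1/\eps}\},$$
take $x_v,t_v,\eta'$ from Lemma \ref{Tree}, and choose an integer $J\geq1$ with $r_0^J\leq\eta'$. We shall use only the branching blocks and the zoom blocks of length at most $J$.

\smallskip
{\it Step 2: the coefficients.} After a translation and a dilation, we may assume $x_\emptyset=0$ and $t_\emptyset=\delta/2$. We construct framed balls $B^v=B_{R_v}(x_v)$, starting with $B^\emptyset=B_1$, such that
\begin{equation}\label{radii}
2t_v/\delta\leq R_v<2t_v/(\delta r_0).
\end{equation}
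Suppose $B^v$ is given. In its coordinates, $(x_{v1},\dots,x_{vK})$ belongs to the compact set of Step 1. Insert a branching block whose children are the balls $B_{rR_v}(x_{vi})$. Since $r\geq\eta$, we have $rR_v\geq2t_{vi}/\delta$. So there is an integer $k_{vi}\geq0$ for which $R_{vi}:=r_0^{k_{vi}}rR_v$ satisfies \eqref{radii}. We pass from the child to $B^{vi}$ by inserting $\lceil k_{vi}/J\rceil$ nested zoom blocks.

Let $\bar k_v$ be the sum of the numbers $k$ along the branch leading to $v$. Then
$$r_0^{\bar k_v}\geq R_v\geq t_v/t_\emptyset\geq r_0^{J|v|},$$
so $\bar k_v\leq J|v|$. Consequently,
\begin{equation}\label{count}
B^v\text{ is reached through $|v|$ branching blocks and at most $2|v|$ zoom blocks.}
\end{equation}

Let $\mathcal B$ be the family of all balls in which a block is inserted, and let $a_B$ be the block inserted in $B$. The functions $a_B-I$ have disjoint supports. Define
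$$a:=I+\sum_{B\in\mathcal B}(a_B-I),\qquad N_n:=\bigcup_{|v|=n}B^v.$$
Only finitely many blocks are used, so $a$ satisfies {\bf (H)} and $|\nabla^ka_B|\leq C_kR_B^{-k}$. Also $\bar N_{n+1}\subset N_n$ and $|N_n|\leq2^{-dn}|B_1|$. Every $B^v$ meets $S$ and the radii tend to $0$ uniformly, so $\bigcap_n\bar N_n\subset S$. Outside this intersection the sum is locally finite. This proves (i).

We have $R_{vv'}\leq\eta^{|v'|}R_v/r_0$ and $K\eta^\eps\leq1/2$, and the radii decrease geometrically along a chain of zoom blocks. Hence, for $kp\leq d-\eps$ and $B\in\mathcal B$,
\begin{equation}\label{sum}
\sum_{B'\in\mathcal B,\,B'\subset B}\int|\nabla^ka_{B'}|^p\leq C\sum_{B'\in\mathcal B,\,B'\subset B}R_{B'}^{d-kp}\leq CR_B^{d-kp}.
\end{equation}
So the series for $a-I$ converges in $W^{k,p}$. Now fix a ball $B_t(x)$. The balls $B\in\mathcal B$ with $R_B\geq t$ contribute at most $Ct^{d-kp}$ to $\int_{B_t(x)}|\nabla^ka|^p$. Among the remaining balls which meet $B_t(x)$, the maximal ones are disjoint and lie in $B_{3t}(x)$. Each is either $B_1$ or a child of a ball of radius at least $t$, and in the latter case its radius is at least $ct$. So their number is bounded, and \eqref{sum} gives \eqref{Morrey}. This proves (ii).

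\smallskip
{\it Step 3: two sequences of subsolutions.} Let $\bar g$ be a smooth function on $\R^d$ equal to $g$ outside $B_{1/2}$. Take $\chi\in C_c^\infty(B_1)$ with $0\leq\chi\leq1$ and $\chi=1$ on $B_{1/2}$, and put $a^\pm_*:=I\pm\frac14\chi\nabla^2q$. Then
$$L_{a_*^\pm}(\pm q+\gamma\bar g)=2\chi+\gamma\Delta\bar g\pm\tfrac\gamma2\chi\,(\partial_1^2-\partial_2^2)\bar g.$$
Since $\Delta\bar g\geq0$ wherever $\chi\neq1$, we can fix $\gamma_0\in(0,1/(2C_0)]$ such that
\begin{equation}\label{cap}
L_{a_*^\pm}(\pm q+\gamma\bar g)\geq0\quad\text{on }\R^d\quad\text{for all }\gamma\in[0,\gamma_0].
\end{equation}

Fix a sign. Start with the coefficients $I$ and the function $\pm q+\gamma_0g$, which is a subsolution away from $0$. We modify this function each time a block is inserted. Suppose that, in the coordinates of a ball $B\in\mathcal B$, it is an affine function plus
\begin{equation}\label{form}
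c(\pm q+\gamma g),\qquad c>0,\quad0<\gamma\leq\gamma_0.
\end{equation}
When we insert the block in $B$, we replace \eqref{form} by $c(\pm u+\gamma w)$, with $u,w$ from Proposition \ref{Block}. By (a) and (b), the result is a smooth subsolution for the new coefficients away from its poles. By (c), in the $i$-th child it is an affine function plus $c'(\pm q+\gamma'g)$, where
$$c'=cc_i(1\pm\gamma\theta_i)>0,\qquad0<\gamma'=\frac{\gamma\lambda_i}{1\pm\gamma\theta_i}\leq2\lambda_i\gamma.$$
So a branching block multiplies $\gamma$ by at most $2C_0/K$, and a zoom block multiplies it by at most $2C_0$. By \eqref{count}, a ball reached through exactly $n$ branching blocks has
$$\gamma\leq\gamma_0(2C_0/K)^n(2C_0)^{2n}\leq\gamma_0.$$
Hence \eqref{form} holds at every stage.

Stop on reaching the balls $B^v$ with $|v|=n$. In the coordinates of each of them, replace $g$ by $\bar g$ and the coefficients $I$ by $a_*^\pm$. By \eqref{cap}, we obtain smooth $a_n^\pm$ and $p_n^\pm$ on all of $\R^d$ such that
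\begin{equation}\label{final}
L_{a_n^\pm}p_n^\pm\geq0,\qquad p_n^\pm=\pm q+\gamma_0g\ \text{ outside }B_1,\qquad a_n^\pm=a\ \text{ outside }N_n.
\end{equation}
The matrices $a_n^\pm$ satisfy {\bf (H)} with a constant independent of $n$.

\smallskip
{\it Step 4: two weak solutions.} Fix $x\in\R^d$ and $R>\max\{|x|,1\}$. Let $X^{n,\pm}$ start from $x$ and solve \eqref{SDE} with the matrix $a_n^+$ up to its exit time from $B_R$, and with $a_n^\pm$ afterwards. The coefficients are smooth. So these processes are well defined, and with the same $Z$ they leave $B_R$ at the same point $Y_n$. It\^o's formula between the exit times from $B_R$ and $B_{2R}$, together with \eqref{final}, gives
$$\pm\E\,q(X^{n,\pm}_{T_{2R}})+\gamma_0(2R)^{-d}\geq\pm\E\,q(Y_n)+\gamma_0R^{-d}.$$
Adding the two inequalities, we get for all $n$
$$\E\,q(X^{n,+}_{T_{2R}})-\E\,q(X^{n,-}_{T_{2R}})\geq2\gamma_0(1-2^{-d})R^{-d}.$$
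By Lemma \ref{Limit}, along a subsequence the laws of $X^{n,\pm}$ converge to solutions $\P^\pm$ of the martingale problem $(L_a,\delta_x)$, and this inequality passes to the limit. Hence $\P^+\neq\P^-$, which proves (iii).
\end{proof}

\end{document}
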